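\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\BSA}{\widehat{\mathit{BSA}}}
\newcommand{\BSD}{\widehat{\mathit{BSD}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
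\newcommand{\z}{\mathbf z}
\newcommand{\vg}{\mathfrak g}
\newcommand{\tc}{\underline c}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{Stable bordered contact invariants and the twisted contact class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alishahi, F\"oldv\'ari, Hendricks, Licata, Petkova and V\'ertesi defined contact invariants in bordered sutured Floer homology which pair to the untwisted Ozsv\'ath--Szab\'o class. We show that these invariants stabilize to the twisted class. Given a convex splitting of a contact three-manifold, we attach one-handles to one side and then push the splitting surface across a sequence of bypasses. The direct limit of the untwisted groups of that side is isomorphic to a twisted Floer homology of the whole manifold, and the isomorphism matches the contact classes.

It follows that the totally twisted class vanishes if and only if the bordered invariant of some embedded handlebody vanishes. The handlebody can be taken to be one side of any given Heegaard splitting. The least genus of such a handlebody is zero exactly for overtwisted structures, is never one, and takes every larger value.
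\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The contact class of Ozsv\'ath and Szab\'o \cite{OS05} is one of the main tools for proving that a contact three-manifold is tight. It vanishes for overtwisted structures, but also for many tight ones \cite{GHV,Massot}. Twisted coefficients give a stronger invariant, which is nonzero for every weakly fillable structure \cite{OS04}. Even the totally twisted class can vanish on a tight manifold \cite{GH}, and one would like to know what part of the manifold is responsible when it does.

Invariants of manifolds with boundary give half of an answer. Honda, Kazez and Mati\'c defined a contact class in sutured Floer homology, together with gluing maps that preserve it \cite{HKM09,HKM08}. Alishahi, F\"oldv\'ari, Hendricks, Licata, Petkova and V\'ertesi \cite{AFHLPV} used foliated open books to define classes $c_A$ and $c_D$ in bordered sutured Floer homology. Their main theorem says that these classes are invariants, up to equivalence, once a boundary foliation and a distinguished leaf are fixed. They also proved that the classes of two pieces pair to the untwisted class of the union, and that $c_A$ corresponds to the sutured class. Min and Varvarezos \cite{MV} later gave a construction that needs no foliation, with a pairing theorem and an interpretation of the algebra action by bypasses. Guth and Kang \cite{GK} proved naturality of bordered Floer homology, and Leigon and Salmoiraghi \cite{LS} compared the bordered and sutured gluing maps.

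These results keep the splitting surface fixed and pass information from the pieces to the whole. For a fixed surface there is no converse, since every contact manifold is a union of handlebodies with nonzero classes \cite{EO}. More is known when a torus is allowed to move. Golla \cite{Golla} and Etnyre, Vela-Vick and Zarev \cite{EVZ} identified the direct limit of the sutured groups of a Legendrian knot complement, under negative stabilization, with the minus version of knot Floer homology. See \cite{CM} for links, and \cite{LiYe} for related sequences of bypasses on tangle complements in instanton theory. We take the idea of passing to a limit from these papers.

\subsection{Results}
In this paper we extend the invariance and gluing theorems of \cite{AFHLPV} to a moving splitting surface of any genus. In the limit, gluing becomes an isomorphism and recovers twisted coefficients. We work over $\F=\Z/2$.

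We first observe that, for a contact manifold $N$ with foliated boundary, $c_A$ and $c_D$ are both determined by a single class $c(N)\in\SFH(-N)$, the sutured class. It depends on neither the foliation nor the distinguished leaf (Proposition~\ref{prop:canonical}). We call it the \emph{bordered class} of $N$. Our main result is the following.

\begin{maintheorem}\label{thm:limit}
Let $(Y,\xi)=M^L\cup M^R$ be a closed connected contact three-manifold, split along a convex surface, with $M^R$ connected. There are submanifolds
\[M^L\subset N_0\subset N_1\subset\cdots\subset Y\]
such that $N_0$ is obtained from $M^L$ by attaching contact one-handles, $N_{n+1}$ is obtained from $N_n$ by attaching bypasses, and the following holds. For $\Lambda=\F[H_2(Y,N_0)]$ there is an isomorphism
\[\varinjlim_n \SFH(-N_n)\cong\HF(-Y;\Lambda),\]
where the limit is taken over the gluing maps. It sends the common image of the bordered classes $c(M^L),c(N_0),c(N_1),\dots$ to the twisted contact class $c(Y;\Lambda)$.
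\end{maintheorem}

Theorem~\ref{thm:general} gives a version for manifolds with boundary, and identifies each group in the sequence. The groups on the left are untwisted. Applying the augmentation $\Lambda\to\F$ recovers the class computed in \cite[Theorem 2]{AFHLPV}. When $Y\setminus N_0$ is a neighborhood of a null-homologous Legendrian knot, Theorem~\ref{thm:limit} amounts to inverting $U$ in the result of \cite{EVZ}. Our proof is different: it is a local computation on a partial open book, and it needs no homological hypothesis.

The right-hand side does not involve the convex position of the surface. We therefore obtain a stronger form of invariance.

\begin{maincorollary}\label{cor:stable}
Up to isomorphism, the limit group and its contact class depend only on the isotopy class of $\xi$ and the smooth isotopy class of $N_0$.
\end{maincorollary}

Theorem~\ref{thm:limit} also gives a converse to the gluing theorem. Call $V\subset M$ a \emph{Heegaard handlebody} if $V$ is a handlebody and $M$ is obtained from it by attaching two-handles and, when $M$ is closed, a three-handle. Write $\tc(M)$ for the contact class with coefficients in $\F[H_2(M)]$.

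\begin{maintheorem}\label{thm:converse}
For a connected contact three-manifold $(M,\xi)$, closed or with convex boundary, the following are equivalent.
\begin{enumerate}
\item The totally twisted class $\tc(M)$ vanishes.
\item Some handlebody in $M$ with convex boundary has vanishing bordered class.
\item Every Heegaard handlebody in $M$ is smoothly isotopic to one with convex boundary and vanishing bordered class.
\end{enumerate}
\end{maintheorem}

Both statements are sharp. Theorem~\ref{thm:converse} fails for the untwisted class, and Theorem~\ref{thm:limit} fails without the one-handles; see Example~\ref{ex:sharp}.

One may ask whether handlebodies of bounded genus suffice. Define the \emph{vanishing genus} $\vg(M,\xi)$ to be the least genus of a handlebody as in (2), and set it equal to $\infty$ if there is none. This refines the vanishing of the contact class by a number, in the spirit of algebraic torsion \cite{LW} and spectral order \cite{KMVW}. We determine its range.

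\begin{maintheorem}\label{thm:genus}
The vanishing genus has the following properties.
\begin{enumerate}
\item It is zero if and only if $\xi$ is overtwisted.
\item It is infinite if and only if $\tc(M)\neq0$. Otherwise it is at most the least genus of a Heegaard handlebody in $M$.
\item It is never equal to one.
\item Every integer $g\geq2$ is the vanishing genus of a closed contact manifold.
\end{enumerate}
\end{maintheorem}

Part (1) is formal; the substance is in the other three. Honda \cite{Honda02} found a tight genus four handlebody on which a Legendrian surgery is overtwisted, so that its class vanishes. Theorem~\ref{thm:genus} gives the least genus in which tightness can go undetected.

\begin{maincorollary}\label{cor:two}
There is a tight genus two handlebody with vanishing bordered class, and there is none of smaller genus.
\end{maincorollary}

\subsection{Further directions}
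We do not give an algorithm for the vanishing genus; by Theorem~\ref{thm:genus}(1), such an algorithm would decide tightness. Our lower bounds come from cyclic covers, so they say nothing about rational homology spheres. It would be interesting to find bounds in that case, and to compare $\vg$ with the spectral order. We have not treated integer coefficients.

\subsection*{Organization}
Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:invariance} identifies $c_A$ and $c_D$ with a single class. Section~\ref{sec:construction} constructs a family of finite subcomplexes of the twisted complex. Section~\ref{sec:gluing} shows that a bypass enlarges such a subcomplex by one step, and proves Theorem~\ref{thm:limit}. Section~\ref{sec:relation} proves Theorem~\ref{thm:converse} and the first three parts of Theorem~\ref{thm:genus}. Section~\ref{sec:examples} contains the examples which give the last part.

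\section{Preliminaries}\label{sec:prelim}

\subsection{Background in contact geometry}
We assume familiarity with convex surface theory \cite{Honda00}. Contact manifolds are compact with convex boundary unless stated otherwise. Submanifolds have codimension zero and convex boundary, and lie in the interior. We suppress invariant collars. For Floer-theoretic purposes, a closed manifold is identified with the complement of a Darboux ball.

A contact one-handle is attached at two points of the dividing set, and a contact two-handle along a curve meeting the dividing set twice. A bypass attachment consists of a one-handle followed by a two-handle whose attaching curve runs once over the one-handle and crosses the dividing set once there \cite{Ozbagci}. Suppose that $M$ is connected, that $N\subset M$ is nonempty, and that every component of $M\setminus N$ meets $\partial M$. Then $M$ is obtained from $N$ by attaching contact one-handles and then contact two-handles \cite{JZ,LS}.

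We describe a \emph{partial open book} by a compact oriented surface $S$, disjoint properly embedded arcs $a_i\subset S$, and an embedding $h$ of a neighborhood of these arcs into $S$ which is the identity near $\partial S$. Its contact manifold is obtained from the standard contact handlebody $S\times[-1,1]$, with dividing set $\partial S\times\{0\}$, by attaching contact two-handles along the curves
\[(a_i\times\{1\})\cup(h(a_i)\times\{-1\}).\]
Every contact manifold with nonempty boundary arises in this way. Arc slides and positive stabilizations do not change it. See \cite{HKM09,BS}.

\subsection{Heegaard Floer theories}
We write $\SFH(-M)$ for $\SFH(-M,-\Gamma)$, where $\Gamma$ is the dividing set, and $c(M)$ for the class of \cite{HKM09}. These are natural by \cite{JTZ}.

Given a homomorphism from $H_2(M)$ to an abelian group $G$, the complex with coefficients in $\F[G]$ weights each domain by an additive $G$-valued function extending that homomorphism on periodic domains. Different extensions give complexes related by rescaling the generators by elements of $G$. The usual contact generator defines a class $c(M;\F[G])$, well defined up to a unit and compatible with change of coefficients \cite{GH}. For $G=H_2(M)$ this is $\tc(M)$.

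We will use the following facts.

\begin{itemize}
\item[(P1)] The class $c(M)$ is zero if $M$ is overtwisted. It is nonzero if $M$ is a tight ball or is closed and Stein fillable \cite{OS05}, \cite[\S4]{HKM09}.
\item[(P2)] If $N\subset M$ and $c(N)=0$, then $c(M)=0$ \cite[Theorem 1.1]{HKM08}. Legendrian surgery preserves the condition $c(M)\neq0$ \cite[\S4]{HKM09}.
\item[(P3)] A contact one-handle adds a band to the Heegaard surface and does not change the complex. A contact two-handle adds a band and a pair of curves which meet once in the band, at a point $x$, and induces the map $\y\mapsto\y\cup x$. These are the gluing maps of \cite{HKM08}; see \cite{JZ}.
\item[(P4)] If $M$ is closed and weakly fillable, then $\tc(M)\neq0$ \cite[Theorem 4.2]{OS04}.
\item[(P5)] Suppose that $M$ contains a basic slice with a full Lutz twist, whose torus is null-homologous in $M$. Then $\tc(M)=0$. Indeed, the twisted class of this layer is divisible by $t-1$, where $t$ is the class of the torus, and the twisted gluing map is linear and preserves contact classes \cite{GH}.
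\item[(P6)] A taut sutured manifold with annular sutures on every boundary component carries a contact structure with nonzero class. This follows by applying the gluing theorem for $\partial$-parallel surfaces \cite[\S6]{HKM09} to the convex hierarchy of \cite{HKM02}.
\end{itemize}

We count curves in the cylindrical formulation \cite{Lipshitz}, using almost complex structures given by generic paths of complex structures on the Heegaard surface. A curve of index one then consists of trivial strips and exactly one nontrivial component. That component projects into the closure of the support of its domain.

\section{Invariance of the bordered classes}\label{sec:invariance}

Let $(N,\xi,\mathcal F)$ be a foliated contact manifold, and let $\cH$ be a bordered sutured diagram for $-N$ as constructed in \cite[\S3]{AFHLPV}. The matched pairs of its arc diagram are indexed by the set $H_+\sqcup H_-$ of hyperbolic points of $\mathcal F$. Each segment of the arc diagram is oriented from a negative elliptic point to a positive one. It first crosses the separatrices joining its initial point to points of $H_-$, and then those joining its terminal point to points of $H_+$.

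The preferred generator $\x$ occupies the arcs indexed by $H_+$. Its type $A$ idempotent $\iota_+$ corresponds to $H_+$, and its type $D$ idempotent $\iota_-$ corresponds to $H_-$.

\begin{lemma}\label{lem:directed}
The only basis element of the type $A$ algebra with left idempotent $\iota_+$ is $\iota_+$ itself. The same holds for $\iota_-$ in the type $D$ algebra.
\end{lemma}

\begin{proof}
Near an elliptic point the time function of the foliation is the angular coordinate, up to the sign of the point. So each of the two groups of separatrices above is crossed in strictly monotone order of time, and the direction is the same on every segment. Hence we can number the matched pairs so that the numbers strictly increase along every segment, and so that $H_+$ receives the largest ones.

A basis element with a moving strand strictly increases the sum of the occupied numbers. But $H_+$ has the largest sum among sets of its size. For the type $D$ algebra the segments are reversed, and $H_-$ plays the same role.
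\end{proof}

Let $C(\cH)$ be the span of the generators occupying exactly the arcs indexed by $H_+$, with the differential $\partial$ that counts provincial curves.

\begin{proposition}\label{prop:canonical}
\leavevmode
\begin{enumerate}
\item $C(\cH)$ is a submodule of $\BSA(\cH)$ on which the only operation, apart from the action of idempotents, is $m_1=\partial$. It is also a substructure of $\BSD(\cH)$, on which $\delta^1=\iota_-\otimes\partial$.
\item Its homology is $\SFH(-N)$, and both preferred generators $\x_A$ and $\x_D$ represent $c(N)$.
\item A homotopy equivalence of type $A$ or type $D$ between the modules of two such diagrams restricts to a chain map $C(\cH)\to C(\cH')$. If this map sends $[\x]$ to $[\x']$, then the equivalence is homotopic to one that makes $\x$ and $\x'$ equivalent in the sense of \cite{AFHLPV}.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:directed}, since operations with no Reeb chords count provincial curves. By (1), $\x_A$ and $\x_D$ are the same cycle of $C(\cH)$. This complex is the sutured complex of the capped diagram in \cite[\S6]{AFHLPV}, so (2) follows from \cite[Theorem 3]{AFHLPV}.

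For (3), Lemma~\ref{lem:directed} shows that a morphism $f$ has no higher components on $C(\cH)$, and maps it into $C(\cH')$. Suppose $f(\x)=\x'+\partial\mathbf w$. Changing $f$ by the homotopy which sends $\x$ to $\mathbf w$ and all other generators to zero gives $f(\x)=\x'$. The higher components still vanish on $\x$, as the definition of equivalence requires.
\end{proof}

Thus the foliation and the distinguished leaf affect only the ambient module. For every choice, $c_A$ and $c_D$ are determined by $c(N)$, and they vanish in homology of $C(\cH)$ exactly when $c(N)$ does.

\section{Construction of the truncated complexes}\label{sec:construction}

\begin{definition}
A \emph{marked partial open book} $\cO$ is a partial open book with $g$ distinguished arcs $a_1,\dots,a_g$, each having its endpoints labeled $+$ and $-$. We write $M(\cO)$ for its contact manifold, and $N(\cO)$ for the manifold obtained by omitting the marked arcs.
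\end{definition}

So $M(\cO)$ is obtained from $N(\cO)$ by attaching $g$ contact two-handles. Conversely, suppose that $M$ is obtained from $N_0$ by attaching $g$ contact two-handles, and choose a partial open book for $N_0$. The attaching curves can be slid off the two-handles of this partial open book. Each then consists of an arc in $S\times\{1\}$ and an arc in $S\times\{-1\}$, which we take to be $a_j$ and $h(a_j)$. Hence $(M,N_0)=(M(\cO),N(\cO))$ for some $\cO$.

The Heegaard surface $\Sigma$ of $\cO$ consists of a copy of $S$ and one band for each arc. The curves $\alpha_i$ and $\beta_i$ cross once in the $i$th band, at a point $x_i$, and $\x=\{x_i\}$ is the contact generator. The diagram is admissible. As in \cite[\S2]{HKM09}, we draw it entirely in $S$. The curves are then $a_i$ and $h(a_i)$, and their two common endpoints both represent $x_i$. We isotope $h$ so that $h(a_i)$ leaves each endpoint on the right of $a_i$.

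Call a region \emph{interior} if it does not meet $\partial\Sigma$. All domains are supported on interior regions. Two opposite quadrants at $x_i$ lie in regions meeting $\partial\Sigma$. The other two are the wedges between $a_i$ and $h(a_i)$ at the two endpoints. Denote these by $W_i^\pm$, and the multiplicities of a domain $D$ in them by $w_i^\pm(D)$. If $D$ connects $\y$ to $\y'$, the corner condition at $x_i$ reads
\begin{equation}\label{eq:corner}
w_i^+(D)+w_i^-(D)=|\y'\cap\{x_i\}|-|\y\cap\{x_i\}|.
\end{equation}

Define $\ell(D)\in(\half\Z)^g$ by $\ell_j(D)=\half\big(w_j^+(D)-w_j^-(D)\big)$. Let $\cC(\cO)$ be the vector space spanned by the pairs $[\y,k]$, where $\y$ is a generator, $k\in(\half\Z)^g$, and $k_j$ is an integer if and only if $x_j\in\y$. Set
\[\partial[\y,k]=\sum_{\y'}\ \sum_{\substack{D\in\pi_2(\y,\y')\\ \mu(D)=1}}\#\widehat{\mathcal M}(D)\,[\y',k+\ell(D)].\]
The group $\Z^g$ acts by translating $k$.

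By \eqref{eq:corner}, a nonnegative domain either leaves $k_j$ unchanged or moves it from a half-integer to an adjacent integer. So for any box $B=\prod_j[l_j,r_j]$ with integer endpoints, the pairs with $k\in B$ span a subcomplex $\cC_B(\cO)$. We write $\cC_0(\cO)$ when $B=\{0\}$.

\begin{lemma}\label{lem:complexes}
Let $M=M(\cO)$, $N=N(\cO)$ and $\Lambda=\F[H_2(M,N)]$.
\begin{enumerate}
\item $\cC(\cO)$ computes $\SFH(-M;\Lambda)$, and $[\x,0]$ represents $c(M;\Lambda)$.
\item $\cC_0(\cO)$ is the complex of the partial open book for $N$, and $[\x,0]$ represents $c(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cores of the marked two-handles form a basis of $H_2(M,N)$, and they are bounded by the curves $\beta_j$. For a periodic domain $P$, equation \eqref{eq:corner} gives $\ell_j(P)=w_j^+(P)$. Up to a fixed sign, this is the coefficient of $\beta_j$ in $\partial P$. So, with suitable orientations of the cores, the additive function $\ell$ extends the map $H_2(M)\to H_2(M,N)$. Rounding each $k_j$ down identifies $\cC(\cO)$ with the twisted complex. This proves (1).

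The generators of $\cC_0(\cO)$ are those containing every marked $x_j$. By \eqref{eq:corner}, a nonnegative domain between two of them has multiplicity zero near $x_j$. A curve with this domain therefore has a trivial strip at $x_j$. Deleting these strips gives exactly the curves of the diagram in which the marked bands and curves are omitted. This proves (2).
\end{proof}

\section{Gluing}\label{sec:gluing}

\subsection{Stabilizing a marked arc}
Fix a marked arc $a=a_j$ and one of its endpoints $e$. We describe the case where $e$ is labeled $+$. The other case is obtained by exchanging the labels, which negates $k_j$.

Choose a small disk in $S$ that meets $\partial S$ only at $e$, is crossed by $a$ along a diameter, and misses all the other curves. Isotope $h$ to be the identity on this disk, so that $h(a)$ leaves $a$ to the right at the far end of the diameter. This moves the tip of $W_j^+$ to that point.

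Remove a smaller concentric open disk from $S$, and call the result $S'$. What remains of the first disk is an annulus
\[A=(\R/2\Z)\times[0,2],\]
with oriented coordinates $(\theta,r)$. We arrange that $\{r=0\}$ is the new boundary circle, that $e=(0,2)$, and that $a\cap A=\{\theta=0\}\cup\{\theta=1\}$. The arc $a$ has been cut into a short arc $b=\{\theta=0\}$ and a long arc $a'$.

Let $\tau(\theta,r)=(\theta+r,r)$, a right-handed Dehn twist in $A$, and put $h'=h\circ\tau$. Define $\cO'$ by replacing $S$ with $S'$, $h$ with $h'$, and $a$ with the two arcs $a'$ and $b$. The arc $a'$ is unmarked. The $j$th marked arc is $b$, with $e$ still labeled $+$.

\begin{lemma}\label{lem:bypass}
$N(\cO')$ is obtained from $N(\cO)$ by attaching a bypass. There is a contactomorphism $M(\cO')\cong M(\cO)$ which is the identity on $N(\cO)$.
\end{lemma}

\begin{proof}
The page $S'$ is obtained from $S$ by attaching a one-handle with cocore $b$, away from the unmarked arcs and their images. So $N(\cO')$ is obtained from $N(\cO)$ by attaching a contact one-handle and then the two-handle of $a'$. The arc $a'$ misses $b$, and $h'(a')$ crosses $b$ once. Slide the common endpoint $(1,0)$ of these arcs along $\{r=0\}$ onto the one-handle. The attaching curve then runs once over the one-handle and crosses the dividing set once there. This is a bypass.

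In $\cO'$, sliding $a'$ over $b$ gives a copy of $a$ that avoids $A$. The result is the positive stabilization of $\cO$ along a boundary-parallel arc, in which the one-handle and the two-handle of $b$ cancel. The slide and the cancellation both take place outside $N(\cO)$.
\end{proof}

We now describe the Heegaard diagram of $\cO'$. In $A$, the arc $h'(b)$ is $\{\theta=r\}$ and the arc $h'(a')$ is $\{\theta=r+1\}$. The intersection points in $A$ are as follows:
\begin{itemize}
\item the contact point $s$ of $b$, represented by $(0,0)$ and $(0,2)$;
\item the contact point $u$ of $a'$, represented by $(1,0)$ and the other endpoint of $a'$;
\item $v=(1,2)\in a'\cap h'(a')$;
\item $p=(0,1)\in b\cap h'(a')$ and $q=(1,1)\in a'\cap h'(b)$.
\end{itemize}
The four arcs cut $A$ into four triangles and two parallelograms
\[R^+=\{1\le\theta\le2,\ \theta-1\le r\le\theta\},\qquad R^-=\{0\le\theta\le1,\ \theta\le r\le\theta+1\}.\]
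Two of the triangles meet $\{r=0\}$. The other two belong to the regions that meet $\partial S$ on either side of $e$. So the interior regions of the new diagram are the old interior regions together with $R^+$ and $R^-$.

The parallelogram $R^\pm$ contains the wedge at the $\pm$ end of $b$. By \eqref{eq:corner}, $R^+$ is a rectangle from $\{p,q\}$ to $\{u,s\}$, and $R^-$ is a rectangle from $\{p,q\}$ to $\{v,s\}$. The old wedge $W_j^-$ now has its tip at $u$, opposite $R^+$. The old wedge $W_j^+$ has its tip at $v$, opposite $R^-$.

Put $x=x_j$. Write the old generators as $\y$ if they do not contain $x$, and as $\z x$ if they do. The arc $b$ meets the $\beta$-curves only at $s$ and $p$, and $h'(b)$ meets the $\alpha$-curves only at $s$ and $q$. So the new generators are
\[\y s,\qquad \z us,\qquad \z vs,\qquad \z pq.\]

In the formulas below we display only the $j$th coordinate of $k$, and regard the other coordinates as part of $\y$ or $\z$. Split the old differential into the part $d$ covering neither wedge at $x$ and the parts $d^\pm$ covering $W_j^\pm$. For $m\in\Z$ we then have
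\begin{align*}
\partial[\z x,m]&=[(d\z)x,m],\\
\partial[\y,m+\half]&=[d\y,m+\half]+[(d^-\y)x,m]+[(d^+\y)x,m+1].
\end{align*}

\begin{lemma}\label{lem:differential}
For a suitable almost complex structure, the differential of $\cC(\cO')$ is
\begin{align*}
\partial[\z us,m]&=[(d\z)us,m],\\
\partial[\z vs,m]&=[(d\z)vs,m],\\
\partial[\y s,m]&=[(d\y)s,m]+[(d^-\y)us,m]+[(d^+\y)vs,m],\\
\partial[\z pq,m+\half]&=[(d\z)pq,m+\half]+[\z us,m+1]+[\z vs,m].
\end{align*}
\end{lemma}

\begin{proof}
Near the old interior regions, pull back the almost complex structure from the old diagram. Here neighborhoods of $u$ and of $v$ are each identified with a neighborhood of $x$.

At each of $s,u,v$, two opposite quadrants meet $\partial\Sigma$, and the analogue of \eqref{eq:corner} holds. A nonnegative domain therefore covers at most one quadrant at each of these points. In particular, it covers at most one of $R^\pm$, and does so at most once. The closure of that rectangle is disjoint from the closure of the rest of the support. So the nontrivial component of an index one curve lies either over one of $R^\pm$ or over the old regions.

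In the first case the domain is an empty embedded rectangle, which contributes once. Since $\ell_j(R^\pm)=\pm\half$, and the other coordinates of $\ell(R^\pm)$ vanish, these rectangles give the last two terms of the last formula.

In the second case the component avoids $s$, $p$ and $q$, so the new coordinate $k_j$ is unchanged. It has a corner at $u$ exactly when it covers $W_j^-$, and a corner at $v$ exactly when it covers $W_j^+$. It cannot have both, since $u$ and $v$ lie on the same $\alpha$-curve. It is therefore the nontrivial component of an old curve, with the same index and the same multiplicities at the other marked wedges. Conversely, each old curve covers at most one wedge at $x$. Its nontrivial component thus appears in the new diagram, once for each way of completing it by trivial strips. This gives the remaining terms.
\end{proof}

By (P3), the gluing map of the bypass in Lemma~\ref{lem:bypass} is
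\[\sigma\colon\cC_0(\cO)\to\cC_0(\cO'),\qquad[\z x,0]\mapsto[\z us,0].\]

\begin{proposition}\label{prop:step}
There is a chain map $\pi\colon\cC(\cO')\to\cC(\cO)$ with the following properties.
\begin{enumerate}
\item Let $B$ be a box, and let $B'$ be obtained from it by replacing $r_j$ with $r_j+1$. Then $\pi$ restricts to a quasi-isomorphism $\cC_B(\cO')\to\cC_{B'}(\cO)$.
\item The composition $\pi\circ\sigma$ is the inclusion of $\cC_0(\cO)$.
\item The map $\pi$ sends the contact generator to the contact generator.
\end{enumerate}
For a stabilization at the $-$ end, the same holds with $l_j$ replaced by $l_j-1$.
\end{proposition}

\begin{proof}
Define
\begin{align*}
\pi[\y s,m]&=[\y,m+\half],&\pi[\z us,m]&=[\z x,m],\\
\pi[\z pq,m+\half]&=0,&\pi[\z vs,m]&=[\z x,m+1].
\end{align*}
Comparing Lemma~\ref{lem:differential} with the old differential shows that $\pi$ is a chain map. Parts (2) and (3) are immediate.

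The map $\pi$ sends $\cC_B(\cO')$ onto $\cC_{B'}(\cO)$. The kernel of this restriction has a basis consisting of the elements
\[[\z pq,m+\half]\quad\text{and}\quad[\z us,m+1]+[\z vs,m],\qquad l_j\le m<r_j,\]
with the other coordinates ranging over the box. By Lemma~\ref{lem:differential}, the kernel is the mapping cone of an identity map. So it is acyclic, which proves (1).
\end{proof}

\subsection{The limit}

\begin{theorem}\label{thm:general}
Suppose that $M$ is obtained from $N_0$ by attaching $g$ contact two-handles, and let $\Lambda=\F[H_2(M,N_0)]$. Choose a marked partial open book $\cO_0$ for this pair. There are submanifolds $N_0\subset N_1\subset\cdots\subset M$, each obtained from the previous one by attaching $2g$ bypasses, and isomorphisms
\[\SFH(-N_n)\cong H_*\big(\cC_{[-n,n]^g}(\cO_0)\big).\]
They send $c(N_n)$ to the class of $[\x,0]$, and identify the gluing maps with the maps induced by inclusion. Consequently
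\[\varinjlim_n\SFH(-N_n)\cong\SFH(-M;\Lambda),\]
and the limit of the classes $c(N_n)$ is $c(M;\Lambda)$.
\end{theorem}

\begin{proof}
Obtain $\cO_{n+1}$ from $\cO_n$ by stabilizing once for each of the $2g$ choices of an index $j$ and a sign. Put $N_n=N(\cO_n)$. By Lemma~\ref{lem:bypass}, these form a nested sequence in $M$ of the required kind.

Composing the maps of Proposition~\ref{prop:step} gives quasi-isomorphisms
\[\cC_0(\cO_n)\to\cC_{[-1,1]^g}(\cO_{n-1})\to\cdots\to\cC_{[-n,n]^g}(\cO_0)\]
that preserve the contact generator. By Lemma~\ref{lem:complexes}(2), the first complex computes $\SFH(-N_n)$. By Proposition~\ref{prop:step}(2), these quasi-isomorphisms intertwine the gluing maps with the inclusions.

The union of the complexes $\cC_{[-n,n]^g}(\cO_0)$ is $\cC(\cO_0)$, and homology commutes with direct limits. The last assertion now follows from Lemma~\ref{lem:complexes}(1).
\end{proof}

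\begin{proof}[Proof of Theorem~\ref{thm:limit} and Corollary~\ref{cor:stable}]
Let $M$ be the complement in $Y$ of a Darboux ball in $M^R$. It is obtained from $M^L$ by attaching contact one-handles and then contact two-handles. Let $N_0$ be the union of $M^L$ and the one-handles. Then $H_2(M,N_0)=H_2(Y,N_0)$, and by (P3) the gluing map sends $c(M^L)$ to $c(N_0)$. Now apply Theorem~\ref{thm:general}.

The corollary follows because the map $H_2(Y)\to H_2(Y,N_0)$ depends, up to isomorphism, only on the smooth isotopy class of $N_0$.
\end{proof}

\section{Relationship to the totally twisted class}\label{sec:relation}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $V\subset M$ be any handlebody with convex boundary, for instance a Darboux ball. If $M$ is closed, remove a Darboux ball disjoint from $V$. Since $M\setminus V$ is connected, we can attach contact one-handles to $V$ to obtain a handlebody $N_0$ to which Theorem~\ref{thm:general} applies.

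Since $H_2(N_0)=0$, the map $H_2(M)\to H_2(M,N_0)$ is injective. Hence $\Lambda$ is a free module over $\F[H_2(M)]$, with a basis containing $1$. It follows that $c(M;\Lambda)=0$ if and only if $\tc(M)=0$. By Theorem~\ref{thm:general}, this happens if and only if $c(N_n)=0$ for some $n$.

Each $N_n$ is a handlebody, so (1) implies (2). If $c(V)=0$, then $c(N_0)=0$, so (2) implies (1).

Assume (2), with $c(V)=0$, and let $V'$ be a Heegaard handlebody. By general position, a spine of $V$ can be isotoped off the cocores of the handles attached to $V'$. Hence a smooth isotopy carries $V$ into the interior of $V'$. Applying the inverse isotopy to $V'$, and perturbing its boundary to be convex, gives a handlebody containing $V$. Its class vanishes by (P2). This proves (3). Finally, (3) implies (2) because Heegaard handlebodies exist.
\end{proof}

The next lemma is a consequence of Honda's classification results.

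\begin{lemma}\label{lem:solid}
A tight solid torus $V$ with convex boundary has $c(V)\neq0$.
\end{lemma}

\begin{proof}
By tightness, the dividing set consists of $2n$ parallel essential curves that are not meridians. If $n=1$, then $V$ embeds in a Stein fillable lens space \cite[\S4.6]{Honda00}, and we apply (P1) and (P2).

Suppose $n>1$. A convex meridian disk with efficient Legendrian boundary provides a bypass inside $V$, attached along an arc that meets three consecutive dividing curves. Removing it leaves a tight solid torus $V'$ with $2n-2$ dividing curves. The layer between $\partial V'$ and $\partial V$ is the $S^1$-invariant structure over an annulus whose dividing set has $2n-2$ crossing arcs and one arc parallel to the outer boundary \cite[\S5.3]{Honda00}.

Attach outside it a second $S^1$-invariant layer, with $2n-2$ crossing arcs and one arc parallel to the inner boundary. Place this arc so that it shares exactly one endpoint with the previous boundary-parallel arc. The union of the two annuli has only crossing arcs, so the two layers form an invariant collar of $\partial V'$. Thus $V$ embeds in a copy of $V'$, and the lemma follows by induction and (P2).
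\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}(1)--(3)]
By (P1), a ball has vanishing class if and only if it is overtwisted. Every overtwisted disk lies in a ball with convex boundary. This proves (1). Part (2) follows from Theorem~\ref{thm:converse}. If $\vg=1$, then $M$ is tight by (1), and Lemma~\ref{lem:solid} gives a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $S$ be an annulus with one marked arc. If $h$ is a right-handed Dehn twist, the only generator is $x$, and $\cC_{[-n,n]}$ has rank $2n+1$. This is the rank of the sutured group of the complement of a Legendrian unknot with $tb=-1-2n$.

If $h$ is a left-handed twist, there are two more generators $y_\pm$, and the two wedges are bigons. We have
\[\partial[y_+,m+\half]=[x,m+1],\qquad\partial[y_-,m+\half]=[x,m].\]
So $c(N_0)\neq0$, but the class dies after one bypass of either sign.
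\end{example}

\subsection{Manifolds of every vanishing genus}
Fix $k\geq1$. Let $F=F_1\cup A\cup F_2$ be a closed surface, where each $F_i$ has genus $k$ and connected boundary. Here $A=[-1,1]\times S^1$ has oriented coordinates $(s,\phi)$. On $F\times S^1$, with $\theta$ the circle coordinate, consider
\[\alpha=f\,d\theta+\beta.\]
Over $F_i$ we take $f=1$ and let $\beta$ be a Liouville form. We choose it to vanish on the tangents to a nonseparating curve $K_i\subset F_i$.

Over $A$ we take $f=f(s)$ and $\beta=\psi(s)\,d\phi$, with $f\psi'-\psi f'>0$. The curve $(f,\psi)$ turns counterclockwise about the origin, and we let its angle run from a value in $(0,\pi/2)$ to a value in $(7\pi/2,4\pi)$. Then $\alpha$ is a contact form. Each $F\times\{\theta\}$ is convex, with four parallel dividing curves in $A$.

Let $Y_{2k+1}$ be this contact manifold. Let $Y_{2k}$ be the result of Legendrian surgery on $K_1\times\{0\}$ and $K_2\times\{0\}$. We will show that $\vg(Y_g)=g$ for every $g\geq2$.

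\begin{proposition}\label{prop:upper}
We have $\vg(Y_g)\le g$.
\end{proposition}

\begin{proof}
Let $X\subset Y_g$ be the part lying over $F_1$ and over the portion of $A$ that ends at an angle slightly greater than $3\pi$. Perturb $\partial X$ to be convex. After a perturbation of its boundary, the layer between the angles $\pi/2$ and $3\pi$ is a basic slice with a full Lutz twist. Its torus is parallel to $\partial X$, hence null-homologous in $X$. So $\tc(X)=0$ by (P5).

Smoothly, $X$ is the mapping torus of a diffeomorphism of $F_1$. This diffeomorphism is the identity if $g=2k+1$, and a Dehn twist about $K_1$ if $g=2k$. A decomposition of $F_1$ into a disk and $2k$ one-handles exhibits $X$ as a handlebody of genus $2k+1$ with $2k$ two-handles attached.

If $g=2k$, choose two of the one-handles of $F_1$ to have as cores $K_1$ and a curve $K'$ crossing it once. The two-handle corresponding to $K'$ runs along $K'$ and along its twisted image. It passes exactly once over the one-handle of $K_1$, and cancels it.

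In both cases $X$ has a Heegaard handlebody of genus $g$. Apply Theorem~\ref{thm:converse} to $X$.
\end{proof}

For the lower bound we lift handlebodies to cyclic covers. There are two kinds of cover, treated in the next two lemmas.

\begin{lemma}\label{lem:slab}
Let $G$ be a closed surface of positive genus. Give $G\times\R$ an invariant contact structure whose dividing set $\Gamma$ has no contractible component. Then $c(G\times[-L,L])\neq0$ for every $L>0$.
\end{lemma}

\begin{proof}
The sutured manifold $(G\times[0,1],\Gamma\times\{0,1\})$ is irreducible. Its regions $R_\pm$ are incompressible and have Euler characteristic $\chi(G)$. A surface homologous to $R_\pm$ relative to the sutures can be closed up by annuli lying over $\Gamma$. The closed surface maps to $G$ with degree one, so its Thurston complexity is at least that of $G$. Hence the sutured manifold is taut.

By (P6), it carries a contact structure with nonzero class. By Giroux flexibility, a collar of $G\times\{1\}$ in that structure contains a copy of $G\times[-L,L]$. Now apply (P2).
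\end{proof}

The next proof adapts the Eliashberg--Thurston construction of semi-fillings \cite{ET}. Related weak fillings of $S^1$-invariant structures appear in \cite{NW}.

\begin{lemma}\label{lem:filling}
Let $\hat F\to F$ be a connected finite cover in which each component of the preimage of $A$ is nonseparating and maps homeomorphically to $A$. Then the pulled-back contact structure on $\hat F\times S^1$ is weakly fillable.
\end{lemma}

\begin{proof}
Let $A_i$ be the lifts of $A$. Their cores are nonzero in real homology. So there is a closed one-form $\nu$ on $\hat F$ with $\nu=c_i\,d\phi$ on $A_i$ and every $c_i\neq0$. Let $\omega_0$ be an area form on $\hat F$. Let $\kappa$ be a one-form equal to $\kappa_i(s)\,ds$ on $A_i$ and supported in the interiors of these annuli. Put
\[\Omega=\omega_0+\delta\,\nu\wedge d\theta,\qquad\alpha_\pm=f\,d\theta\pm\beta+\kappa.\]
Since $d\kappa=0$ and $\kappa\wedge d\alpha_\pm=0$, the form $\alpha_+$ is a positive contact form and $\alpha_-$ is a negative one, for every $\kappa$. By Gray stability, $\ker\alpha_+$ is isotopic to the given structure.

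Away from the annuli,
\[\alpha_\pm\wedge\Omega=(\omega_0\pm\delta\,\beta\wedge\nu)\wedge d\theta,\]
which is positive for small $\delta>0$. Fix such a $\delta$. Over $A_i$,
\[\alpha_\pm\wedge\Omega=(f\omega_0+\delta c_i\kappa_i\,ds\wedge d\phi)\wedge d\theta.\]
As $f>0$ near $\partial A_i$, this is positive if $c_i\kappa_i$ is nonnegative and is large on $\{f\le\half\}$.

For small $\epsilon>0$, the form $\Omega+\epsilon\,d(t\alpha_+)$ on $[-1,1]\times\hat F\times S^1$ is symplectic. It dominates $\ker\alpha_+$ at $t=1$ and $\ker\alpha_-$ at $t=-1$. So it is a weak semi-filling, and capping the end $t=-1$ gives a weak filling \cite{Eliashberg}.
\end{proof}

\begin{proposition}\label{prop:lower}
Every handlebody $V\subset Y_g$ of genus less than $g$ has $c(V)\neq0$.
\end{proposition}

\begin{proof}
We first describe the cyclic covers of $Y_g$. When $g$ is even, the meridian of $K_i$ is null-homologous in the complement of $K_1\cup K_2$, since there is a torus that meets $K_i$ once and misses the other curve. So $H^1(Y_g)$ consists of the classes on $F\times S^1$ that vanish on $K_1$ and $K_2$. A cyclic cover of $Y_g$ defined by such a class is obtained from the corresponding cover of $F\times S^1$ by Legendrian surgery on the lifts of the $K_i$. For both parities,
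\[H^1(Y_g;\Q)=\Q[d\theta]\oplus U_1\oplus U_2,\qquad U_i\subset H^1(F_i;\Q),\qquad\dim U_i=g-1.\]
Let $E$ be the subspace of classes that vanish on $H_1(V)$. Then $\dim E\geq(2g-1)-(g-1)=g$. The handlebody $V$ lifts to each cyclic cover defined by an integral class in $E$.

Suppose first that some class in $E$ has nonzero $d\theta$-component. We may take it to be integral and primitive. The flow of $\partial_\theta$ acts freely on the corresponding infinite cyclic cover of $F\times S^1$. That cover is therefore $G\times\R$ with an invariant contact structure, where $G$ is a finite cover of $F$. Its dividing set is the preimage of that of $F$, so it has no contractible component. Since $V$ is compact, it embeds in the result of finitely many Legendrian surgeries on some $G\times[-L,L]$. Lemma~\ref{lem:slab} and (P2) give $c(V)\neq0$.

Otherwise $E\subset U_1\oplus U_2$. By dimension, $E$ lies in neither summand. So it contains an integral class $\omega_1+\omega_2$ with both $\omega_i\in U_i$ nonzero. Choose a prime $p$ dividing neither $\omega_i$, and let $\hat F\to F$ be the associated $p$-fold cyclic cover. The preimages of $F_1$ and $F_2$ are connected. The core of $A$ is null-homologous, so these preimages are joined by $p\geq2$ copies of $A$. Each copy is therefore nonseparating.

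By Lemma~\ref{lem:filling}, $\hat F\times S^1$ is weakly fillable. Legendrian surgery preserves weak fillability \cite{EH}, so the corresponding cover of $Y_g$ is weakly fillable too. Its totally twisted class is nonzero by (P4). Since it contains $V$, Theorem~\ref{thm:converse} gives $c(V)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}(4) and Corollary~\ref{cor:two}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\vg(Y_g)=g$. In particular $Y_2$ is tight and contains a genus two handlebody with vanishing class. Smaller genus is excluded by (P1) and Lemma~\ref{lem:solid}.
\end{proof}

\begin{remark}
The manifold $X$ in Proposition~\ref{prop:upper} has vanishing genus $g$ and a Heegaard handlebody of genus $g$. So the bound in Theorem~\ref{thm:genus}(2) is attained for every $g\geq2$. The passage from $Y_{2k+1}$ to $Y_{2k}$ also shows that Legendrian surgery can lower the vanishing genus. By Wand's theorem \cite{Wand}, on a closed manifold it cannot lower a positive value to zero.
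\end{remark}

\subsection{Sharpness}

\begin{example}\label{ex:sharp}
The three-torus carries weakly fillable contact structures with Giroux torsion, whose untwisted classes vanish \cite{GHV,GH}. By (P4) and Theorem~\ref{thm:converse}, every handlebody in them has nonzero class. So twisted coefficients cannot be removed from Theorem~\ref{thm:converse}.

Next, split $Y_3=F\times S^1$ along two fibers, so that $M^L$ and $M^R$ are both copies of $F\times[0,1]$. Any submanifold smoothly isotopic to one of them lifts to $F\times\R$. By Lemma~\ref{lem:slab} and (P2), its bordered class is nonzero. On the other hand, $\tc(Y_3)=0$, so the class of $Y_3$ vanishes with every choice of coefficients. Thus no sequence of bypasses attached to $M^L$ alone can satisfy the conclusion of Theorem~\ref{thm:limit}.
\end{example}

\end{document}
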